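# Every group is the index group of a C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every group is the index group Inv(A)/Exp(A) of a unital C\*-algebra. The algebra can be chosen residually finite-dimensional, or properly infinite, or, for countable groups, simple and separable. For non-trivial groups its exponential spectrum is non-commutative, which answers the remaining question of Klaja and Ransford. The main tool is a van Kampen theorem that determines all projections and all homotopy classes of invertibles after unitaries are freely adjoined to a C\*-algebra. It also shows that the full C\*-algebra of a free group has that free group as its index group, and it proves the Ara–Goodearl conjecture on separated graphs.

## 1. Introduction

The *index group* of a unital complex Banach algebra $A$ is the group $\Lambda(A)=\operatorname{Inv}(A)/\operatorname{Exp}(A)$ of components of its invertible group. For a C\*-algebra it equals $U(A)/U_0(A)$. The *exponential spectrum* of $a\in A$ is $\epsilon(a)=\{\lambda:\lambda-a\notin\operatorname{Exp}(A)\}$.

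### Previous results

Determining which groups are index groups is recorded as an open problem in Schröder's survey [Sc]. Countable abelian groups occur as $K_1$-groups of purely infinite simple algebras, for which $\Lambda=K_1$ [Cu]. Finite and non-abelian examples come from algebras of matrix-valued functions [Yu, Pa].

Klaja and Ransford [KR] used $\pi_4(GL_2(\mathbb C))=\mathbb Z/2$ to find $a,b$ with $\epsilon(ab)\setminus\{0\}\ne\epsilon(ba)\setminus\{0\}$. They asked whether this can happen for operators on a Banach space, and whether it forces torsion in $\Lambda(A)$. Horváth and Kania [HK] answered the first question positively and left the second open.

Such a pair forces $\Lambda(A)\to K_1(A)$ to be non-injective. Toms [To] recently constructed a simple nuclear C\*-algebra with an element of order two in this kernel. The preprint [PI] shows that injectivity can fail for a properly infinite algebra, answering a question of Blanchard, Rohde and Rørdam [BRR]; see also the earlier claim [PI′].

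### New results

We write RFD for "residually finite-dimensional".

**Theorem A.** *For every group $G$ there is a unital C\*-algebra $A$ with $\Lambda(A)\cong G$ such that*

> (J) *every element of $\Lambda(A)$ equals $[1-ab]$ for some $a,b\in A$ with $1-ba\in\operatorname{Exp}(A)$.*

*One can require any one of the following:*

- (a) *$A$ is RFD;*
- (b) *$A$ is properly infinite;*
- (c) *$A$ is simple, separable and stably finite, provided $G$ is countable.*

If $G\neq1$, then (J) gives $a,b$ with $1\in\epsilon(ab)\setminus\epsilon(ba)$. So non-commutativity of the exponential spectrum imposes no restriction on the index group except non-triviality. In particular, the torsion question [KR, Question 4.1] has a negative answer.

Since $1-ab$ and $1-ba$ have the same $K_1$-class, all of $G$ dies in $K_1(A)$. The failure of $K_1$-injectivity can therefore be prescribed, for both simple and properly infinite algebras. Countability is necessary for separability in (c). We do not claim that our algebras are nuclear.

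Below, $V(A)$ is the Murray–von Neumann monoid, and free products of C\*-algebras are full and unital.

**Theorem B.**

1. *For every free group $\mathbb F$, the natural map $\mathbb F\to\Lambda(C^*(\mathbb F))$ is an isomorphism.*
2. *If $A_1,A_2$ are finite unital C\*-algebras, then $\Lambda(A_1*A_2)\cong\Lambda(A_1)*\Lambda(A_2)$.*
3. *$\Lambda(\mathcal O_2*\mathcal O_2)$ is free of rank two.*
4. *For every finitely separated graph, the natural map $M(\mathsf E,\mathsf C)\to V(C^*(\mathsf E,\mathsf C))$ is an isomorphism.*

Part 4 was conjectured by Ara and Goodearl [AG].

**Theorem C.** *Every separable unital RFD C\*-algebra has a unital embedding into a simple, separable, stably finite C\*-algebra that induces an isomorphism of index groups.*

All three theorems follow from Theorem 2.1, a C\*-analogue of Bergman's theorems on universal ring constructions [Be]. We linearize an invertible element, as in the Atiyah–Bott proof of periodicity [AB]. Invertibility of the resulting pencil is certified by a finite Hermitian matrix. Along a path of pencils, we record *in order* the zero crossings of the eigenvalues of this matrix. This non-abelian spectral flow is a complete homotopy invariant.

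## 2. The structure theorem

Let $B$ be a C\*-algebra, not necessarily unital. Let $\mathcal B$ be the C\*-category whose objects are the projections in matrix algebras over $B$. We treat objects as projective Hilbert modules, describe matrices of morphisms by formulas in variables, and suppress canonical permutations of direct summands. For an endomorphism, $h>0$ means positive and invertible.

Let $\Pi\mathcal B$ be the groupoid with the same objects whose arrows are path components of isomorphisms. Thus $\Pi\mathcal B(X,X)=\Lambda(\operatorname{End}_{\mathcal B}X)$. A triangular automorphism with scalar diagonal entries represents the identity. We use the same notation for other C\*-categories.

The cokernel of a left-invertible morphism $d$ is identified with the projection $1-d(d^*d)^{-1}d^*$. A continuous path of projections $q_\tau$ can be trivialized by continuous isomorphisms $f_\tau:q_\tau\to Z$. Its *transport* is the class $[f_1^{-1}f_0]$. This depends only on the homotopy class of the path relative to its endpoints.

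Fix **non-zero** objects $S_t,R_t$, indexed by a set $T$. A *model* is a representation $\pi$ of $B$ together with unitaries $u_t:\pi(S_t)\to\pi(R_t)$. Every representation is contained in a model: add a faithful representation and take a sufficiently large infinite multiple.

A *polynomial* is a formal sum of composites of morphisms of $\mathcal B$ and the symbols $u_t,u_t^*$. Let $\mathcal A$ be the C\*-category, with the same objects as $\mathcal B$, obtained by separating and completing the polynomials in the supremum norm over all models. Then $\mathcal B\subset\mathcal A$ isometrically. Let $\bar{\mathcal A}$ be obtained by adjoining the ranges of all projections of $\mathcal A$ as objects.

Throughout, $E=\bigoplus_tE_t$ denotes a $T$-graded Hilbert space of finite total dimension. Put
$$S_E=\bigoplus_t E_t\otimes S_t,\qquad R_E=\bigoplus_tE_t\otimes R_t,\qquad u_E=\bigoplus_t1\otimes u_t .$$
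Operators on $E$ always preserve the grading. They act on $S_E$ and $R_E$ and commute with $u_E$.

Let $\mathcal G$ be the groupoid obtained from $\Pi\mathcal B$ by adjoining arrows
$$\theta_{W,E}:W\oplus S_E\to W\oplus R_E$$
for all objects $W$ and all $E$, subject to these relations:

- **(G1)** $\theta_{W,0}=1$, and $\theta_{W,E}$ is natural for isomorphisms $W\to W'$ in $\mathcal B$ and $E\to E'$.
- **(G2)** $\theta_{W,E\oplus E'}=\theta_{W\oplus R_E,E'}\circ\theta_{W\oplus S_{E'},E}$.

The assignment $\theta_{W,E}\mapsto[1_W\oplus u_E]$ defines a functor $\Phi:\mathcal G\to\Pi\mathcal A$.

**Theorem 2.1.** *The functor $\Phi$ is an isomorphism of groupoids. Every object of $\bar{\mathcal A}$ is isomorphic to an object of $\mathcal B$.*

To apply this, define a square complex $\Sigma$, a commutative version of the Squier complex [GS]. Its vertex set is $V(B)$. For $w\in V(B)$ and $t\in T$ it has an edge $(w,t)$ from $w+S_t$ to $w+R_t$. For each $w$ and each pair $t\ne t'$, a square fills the two evident edge paths from $w+S_t+S_{t'}$ to $w+R_t+R_{t'}$.

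**Corollary 2.2.**

1. *The monoid of isomorphism classes in $\bar{\mathcal A}$ is $V(B)$ modulo the relations $S_t=R_t$.*
2. *If no $S_t$ or $R_t$ is isomorphic in $\mathcal B$ to a summand of $X$, then $\Lambda(\operatorname{End}_{\mathcal B}X)\to\Lambda(\operatorname{End}_{\mathcal A}X)$ is an isomorphism.*
3. *If all automorphism groups in $\mathcal B$ are connected, then $\Lambda(\operatorname{End}_{\mathcal A}X)\cong\pi_1(\Sigma,X)$.*

*Proof.* Part 1 describes the components of $\mathcal G$. In part 2, no generator $\theta_{W,E}$ with $E\ne0$ meets the isomorphism class of $X$.

In part 3, there is exactly one arrow of $\Pi\mathcal B$ between isomorphic objects, and we collapse these arrows. Then (G1) says that $\theta_{W,E}$ depends only on $[W]$ and the dimensions of the $E_t$. Relation (G2) says that it is the product of the corresponding edges in any order. Two orders differ by adjacent transpositions, and these give exactly the squares. ∎

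## 3. Non-abelian spectral flow

### Certificates

A *pencil* is a morphism $\gamma:X\oplus S_E\oplus R_E\to Y$ of $\mathcal B$. Its *value* $\hat\gamma$ is its restriction, in $\bar{\mathcal A}$, to the graph $\{(x,s,u_Es)\}$. The pencil is *regular* if $\hat\gamma$ is left invertible.

For a self-adjoint operator $H$ on $E$, put $\Theta_H=0\oplus H\oplus(-H)$ on $X\oplus S_E\oplus R_E$. Call $H$ a *certificate* for $\gamma$ if
$$\gamma^*\gamma+\Theta_H>0 .$$

For self-adjoint $K$ on $E$, define
$$j_K(x,s)=(x,\,(1-K)s,\,u_EKs).$$
Then $j_K^*j_K\ge\frac12$, and the range of $j_{1/2}$ is the graph. If $K$ commutes with $H$, then $j_K^*\Theta_Hj_K=0\oplus H(1-2K)$. For such $K$ we obtain:
$$\text{if $H$ is a certificate and $H(1-2K)\le0$, then $\gamma j_K$ is left invertible.}\tag{3.1}$$

The next lemma is a form of the lossless S-procedure of control theory; compare [MT, BGH].

**Lemma 3.1.** *A pencil is regular if and only if it has a certificate.*

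*Proof.* One direction is (3.1) with $K=\frac12$.

Suppose there is no certificate. The real affine space $\{\gamma^*\gamma+\Theta_H\}$ then misses the open cone of positive invertible elements. Hahn–Banach separation gives a state $\omega$ on $\operatorname{End}_{\mathcal B}(X\oplus S_E\oplus R_E)$ with $\omega(\gamma^*\gamma)=0$ and $\omega(\Theta_H)=0$ for all $H$.

By the GNS construction, $\omega$ is given by a unit vector $\zeta=(\zeta_X,\xi,\eta)$ for some representation $\pi$ of $B$, and $\pi(\gamma)\zeta=0$. In an orthonormal basis of $E_t$, the $t$-components of $\xi$ and $\eta$ are finite tuples $(\xi_{t,i})_i$ in $\pi(S_t)$ and $(\eta_{t,i})_i$ in $\pi(R_t)$. The equations $\omega(\Theta_H)=0$ say that these tuples have the same Gram matrix.

Enlarge $\pi$ so that all non-zero objects have the same infinite dimension. The isometries $\xi_{t,i}\mapsto\eta_{t,i}$ then extend to unitaries $u_t$. In this model $\zeta$ lies in the graph and is killed by $\gamma$. So $\gamma$ is not regular. ∎

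The certificates of a pencil form a convex set, and each remains a certificate for nearby pencils. By a partition of unity, a continuous family of regular pencils over a compact metric space has a continuous family of certificates.

### Levels

Let $H$ be a certificate for $\gamma$. A *level* is a real number $\lambda$, not an eigenvalue of $H$, such that
$$\gamma^*\gamma+\Theta_H-|\lambda|>0 .$$
Levels exist and persist under small perturbations of $(\gamma,H)$. If $\lambda$ is a level, then $H-\lambda$ is a certificate.

Write $E(<\lambda)$, $E(>\lambda)$ and $E(\lambda,\mu)$ for spectral subspaces of $H$. For levels $\lambda\le\mu$ put
$$N_{\lambda\mu}=X\oplus S_{E(<\mu)}\oplus R_{E(>\lambda)},\qquad N_\lambda=N_{\lambda\lambda}.$$
On $N_{\lambda\mu}$ we have $\Theta_H\le\max(|\lambda|,|\mu|)$. Hence $\gamma|_{N_{\lambda\mu}}$ is left invertible in $\mathcal B$. Let $W_{\lambda\mu}$ be its cokernel, and put $W_\lambda=W_{\lambda\lambda}$.

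Set $F=E(\lambda,\mu)$ and $N'=X\oplus S_{E(<\lambda)}\oplus R_{E(>\mu)}$. The inclusion of $W_{\lambda\mu}$, together with $\gamma$, gives an isomorphism
$$W_{\lambda\mu}\oplus N'\oplus S_F\oplus R_F\cong Y.\tag{3.2}$$
Since $N_\lambda=N'\oplus R_F$ and $N_\mu=N'\oplus S_F$, it induces isomorphisms
$$f:W_{\lambda\mu}\oplus S_F\to W_\lambda,\qquad g:W_{\lambda\mu}\oplus R_F\to W_\mu .$$
Define
$$\vartheta_{\mu\lambda}=[g]\,\theta_{W_{\lambda\mu},F}\,[f]^{-1}\in\mathcal G(W_\lambda,W_\mu),\qquad \vartheta_{\lambda\mu}=\vartheta_{\mu\lambda}^{-1}.$$

Let $P_\lambda$ be the projection onto $E(>\lambda)$. The range of $j_{P_\lambda}$ is $N_\lambda$. By (3.1), applied to $H-\lambda$, the morphism $\gamma j_K$ is left invertible for $K$ on the segment from $\frac12$ to $P_\lambda$. Transport of cokernels along this segment gives
$$c_\lambda\in\Pi\bar{\mathcal A}(\operatorname{coker}\hat\gamma,\,W_\lambda).\tag{3.3}$$

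**Lemma 3.2.**

1. *For any three levels, $\vartheta_{\nu\mu}\vartheta_{\mu\lambda}=\vartheta_{\nu\lambda}$.*
2. *Along a path of pairs $(\gamma,H)$ on which $\lambda,\mu$ remain levels, $\vartheta_{\mu\lambda}$ intertwines the transports of $W_\lambda$ and $W_\mu$ in $\mathcal B$.*
3. *$c_\mu=\Phi(\vartheta_{\mu\lambda})\,c_\lambda$.*

*Proof.* (1) We may assume $\lambda\le\mu\le\nu$. Put $F=E(\lambda,\mu)$, $F'=E(\mu,\nu)$ and $W=W_{\lambda\nu}$. The decomposition (3.2) for $(\lambda,\nu)$ identifies
$$W_{\lambda\mu}=W\oplus S_{F'},\qquad W_{\mu\nu}=W\oplus R_F,$$
$$W_\lambda=W\oplus S_F\oplus S_{F'},\quad W_\mu=W\oplus R_F\oplus S_{F'},\quad W_\nu=W\oplus R_F\oplus R_{F'} .$$
In these coordinates, each of the maps $f,g$ is the identity on the added summand and induces the identity on the quotient by it. So each is triangular with identity diagonal, and is trivial in $\Pi\mathcal B$. The assertion is now (G2).

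(2) Trivialize $W_{\lambda\mu}$ and $F$ along the path. Through $f$ and $g$ this trivializes $W_\lambda$ and $W_\mu$. Apply (G1).

(3) Assume $\lambda\le\mu$, and let $K$ lie in the triangle with vertices $\frac12,P_\lambda,P_\mu$. Then $K\le\frac12$ on $E(<\lambda)$, $K\ge\frac12$ on $E(>\mu)$, and $K$ is a scalar $\kappa$ on $F$. Apply (3.1) to $H-\lambda$ if $\kappa\ge\frac12$, and to $H-\mu$ otherwise. This shows that $\gamma j_K$ is left invertible on the whole triangle.

Thus $c_\mu c_\lambda^{-1}$ is the transport along $K=P_\mu+\kappa(P_\lambda-P_\mu)$, as $\kappa$ decreases from $1$ to $0$. In the coordinates (3.2), these cokernels are trivialized by
$$(w,n,s,r)\mapsto(w,\ \kappa u_Fs-(1-\kappa)r).$$
The transport is therefore $[g(1\oplus-u_F)f^{-1}]=\Phi(\vartheta_{\mu\lambda})$. ∎

### The flow

A pencil is *split with cokernel $W$* if $Y=W\oplus Y'$ orthogonally in $\mathcal B$, the morphism $\gamma$ takes values in $Y'$, and $\hat\gamma$ is an isomorphism onto $Y'$.

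In that case the left-invertible maps $\gamma j_K$ defining (3.3) are all isomorphisms onto $Y'$, by continuity of their cokernels. So $W_\lambda=W$ and $c_\lambda=1$ for every certificate and every level. Moreover, $\gamma$ is left invertible on $N_{\lambda\mu}=N_\lambda\oplus S_F$ and already maps $N_\lambda$ onto $Y'$. Hence $S_F=0$, so $F=0$ and $\vartheta_{\mu\lambda}=1$. Taking levels $\pm\varepsilon$ shows that every certificate of a split pencil is invertible.

Now let $\gamma_\tau$, $0\le\tau\le1$, be a path of regular pencils whose ends are split with cokernels $W$ and $W'$. We adapt Phillips's definition of spectral flow [Ph]. Choose continuous certificates, a partition of $[0,1]$, and a level $\lambda_i$ valid on the $i$-th closed subinterval. Compose the transports of the $W_{\lambda_i}$ in $\mathcal B$, inserting $\vartheta_{\lambda_{i+1}\lambda_i}$ at the partition points. Call the result
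$$\operatorname{sf}(\gamma_\bullet)\in\mathcal G(W,W').$$

**Proposition 3.3.** *The arrow $\operatorname{sf}(\gamma_\bullet)$ is independent of the choices, and has these properties.*

- **(S1)** *It is multiplicative under concatenation, and is the identity on a path of split pencils with constant cokernel.*
- **(S2)** *It is invariant under homotopies of regular paths whose ends stay split with cokernels $W,W'$.*
- **(S3)** *It is unchanged by direct sum with a constant pencil whose value is invertible.*
- **(S4)** *$\Phi(\operatorname{sf}(\gamma_\bullet))$ is the transport of $\operatorname{coker}\hat\gamma_\tau$.*

*Proof.* For fixed certificates, independence of the partition and levels follows from Lemma 3.2(1),(2) on a common refinement.

Given a homotopy as in (S2), choose continuous certificates on the square. Subdivide it into small squares, each with a single level. Transport around each small square is trivial, and Lemma 3.2(1),(2) lets us change levels along common edges. So the product around the large square is trivial. The two sides consisting of split pencils contribute identities.

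Applied to a linear interpolation between two choices of certificates, this argument proves independence of the certificates. It then proves (S2). Property (S1) follows from the definition and the discussion of split pencils.

For (S3), use the direct sum of certificates. A level for the sum is a level for both summands, and the added summand contributes zero to every $W_{\lambda\mu}$ and every $F$.

For (S4), homotopy invariance of transport shows that $c_{\lambda_i}$ intertwines the transports of $\operatorname{coker}\hat\gamma_\tau$ and $W_{\lambda_i}$ on the $i$-th subinterval. Now use Lemma 3.2(3) at the partition points and $c_\lambda=1$ at the ends. ∎

## 4. Proof of Theorem 2.1

### Linearization

Given $E=E^-\oplus E^+$ and an object $Z$, put
$$I=Z\oplus S_{E^-}\oplus R_{E^+},\qquad O=R_{E^-}\oplus S_{E^+},$$
and define $U:I\to O$ by $U(z,s,r)=(u_{E^-}s,\,u_{E^+}^*r)$.

A *realization* $\rho=(\alpha,\beta)$ consists of morphisms
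$$\alpha:X\oplus I\oplus O\to Y,\qquad\beta:X\oplus I\oplus O\to I$$
of $\mathcal B$ such that $n:i\mapsto\beta(0,i,Ui)$ is nilpotent. The equation $i=\beta(x,i,Ui)$ then determines $i$ from $x$. We say that $\rho$ *realizes* the morphism $a:x\mapsto\alpha(x,i,Ui)$ of $\mathcal A$.

The pencil of $\rho$ is
$$\gamma_\rho(x,i,o)=\bigl(\alpha(x,i,o),\ i-\beta(x,i,o)\bigr),$$
and its graph is $\{o=Ui\}$. In the coordinates $(x,i)$, Gaussian elimination gives
$$\hat\gamma_\rho=\begin{pmatrix}1&*\\0&1\end{pmatrix}\begin{pmatrix}a&0\\0&1-n\end{pmatrix}\begin{pmatrix}1&0\\ *&1\end{pmatrix}.\tag{4.1}$$
So $\hat\gamma_\rho$ is invertible, or left invertible, exactly when $a$ is. In the latter case the inclusion $Y\to Y\oplus I$ identifies their cokernels.

Every polynomial has a realization:

- For a morphism of $\mathcal B$, take $I=0$.
- For $u_t$ or $u_t^*$, take $I=S_t$ or $I=R_t$, with $\beta=x$ and $\alpha=o$.
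- For linear combinations, use the *parallel* realization on $I\oplus I'$. It has second map $(\beta,\beta')$, and first map the corresponding combination of $\alpha,\alpha'$.
- For a composite $X\to Y\to Y'$, use the *series* realization on $I\oplus Y\oplus I'$. It has first map $\alpha'(y,i',o')$ and second map $(\beta(x,i,o),\alpha(x,i,o),\beta'(y,i',o'))$.

Nilpotence is preserved because the new operators $n$ are block triangular with nilpotent diagonal blocks.

### Step 1: the invariant

Let $\rho$ realize an isomorphism $a:X\to Y$. Consider the path
$$\gamma^\rho_\tau=\bigl(\tau x,\ (1-\tau)\alpha,\ i-(1-\tau)\beta\bigr)\in X\oplus Y\oplus I .$$
This is the pencil of a realization of $x\mapsto(\tau x,a_\tau x)$, where $a_\tau$ is continuous, $a_0=a$ and $a_1=0$. Hence it is regular for all $\tau$. Its ends are split with cokernels $X$ and $Y$. Define
$$\Psi(\rho)=\operatorname{sf}(\gamma^\rho_\bullet)\in\mathcal G(X,Y).$$

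By (S4) and (4.1), $\Phi\Psi(\rho)$ is the transport of the cokernels of $(\tau,a_\tau)$. A linear homotopy, fixed at the ends, replaces $a_\tau$ by $(1-\tau)a$. The cokernels are then trivialized by $(x,y)\mapsto\tau y-(1-\tau)ax$. Therefore
$$\Phi\Psi(\rho)=[-a]=[a].\tag{4.2}$$

### Step 2: homotopy invariance

Suppose $\rho,\rho'$ realize $a,a'$, and the segment from $a$ to $a'$ consists of isomorphisms. The parallel realizations with first map $(1-s)\alpha+s\alpha'$ all have the same $\Psi$, by (S2).

At $s=0$ we may further scale $\beta'$ to zero without changing the realized morphism. The resulting path of pencils is the direct sum of $\gamma^\rho_\tau$ and the constant pencil $(i',o')\mapsto i'$. By (S3), the common value is $\Psi(\rho)$. By symmetry it is also $\Psi(\rho')$.

Polynomials are dense and isomorphisms form an open set. So each component contains a polynomial, and any two polynomials in it are joined by a polygonal path with polynomial vertices. Hence $\Psi$ is a well-defined map $\Pi\mathcal A\to\mathcal G$, and $\Phi\Psi=\mathrm{id}$.

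### Step 3: multiplicativity

Let $\rho,\rho'$ realize isomorphisms $a:X\to Y$ and $a':Y\to Y'$. In the variables $(x,i,o,y,i',o')$, consider the pencils
$$\delta_{\tau,\tau',\kappa}=\bigl(\tau x,\ \ i-(1-\tau)\beta,\ \ \kappa y-(1-\tau)\alpha,\ \ i'-(1-\tau')\beta',\ \ (1-\tau')\alpha'\bigr).$$
Block triangularity shows that they are regular in three cases.

- If $\tau,\kappa>0$, the first four components of the value form an isomorphism.
- If $\tau>0$ and $\tau'=0$, components 1, 2, 4 and 5 do.
- If $\tau=\tau'=0$, the last four components do, and the pencil is split with cokernel $X$.

These cases cover the tetrahedron with vertices
$$p_0=(0,0,1),\quad p_1=(0,0,0),\quad p_2=(1,0,0),\quad p_3=(1,1,1),$$
because $\tau,\kappa\ge\tau'$ there.

The edge $p_0p_3$ is the path of the series realization, so its flow is $\Psi[a'a]$. The edge $p_0p_1$ has trivial flow by (S1). The edge $p_1p_2$ is the path of $(-\alpha,\beta)$ plus the constant pencil $\gamma_{\rho'}$, so its flow is $\Psi[-a]=\Psi[a]$. The edge $p_2p_3$ is the path of $\rho'$ plus the constant pencil $(x,i,o)\mapsto(x,i)$, so its flow is $\Psi[a']$.

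By (S1) and (S2), $\Psi[a'a]=\Psi[a']\Psi[a]$.

### Step 4: the generators

It remains to check $\Psi\Phi=\mathrm{id}$ on generators. For an isomorphism of $\mathcal B$, take $I=0$. The calculation (4.2) then takes place in $\mathcal B$ and gives $\Psi[a]=[a]$.

For $1_W\oplus u_E$, take $I=S_E$, $O=R_E$, $\alpha=(w,o)$ and $\beta=s$. Then
$$\gamma^\rho_\tau(w,s,i,o)=\bigl(\tau w,\ \tau s,\ (1-\tau)w,\ (1-\tau)o,\ i-(1-\tau)s\bigr).$$
We claim that the scalar $h=\frac12-\tau$ is a certificate. Put $q=\tau^2+(1-\tau)^2\in[\frac12,1]$. The operator $\gamma^*\gamma+\Theta_h$ is given by the scalar quadratic form
$$q|w|^2+q\Bigl|s-\frac{1-\tau}{q}\,i\Bigr|^2+\Bigl(\frac{\tau^2}{q}+h\Bigr)|i|^2+\bigl((1-\tau)^2-h\bigr)|o|^2 .$$
This is positive definite, since $\tau^2+h=(1-\tau)^2-h=q/2$.

For small $\varepsilon>0$, use the level $-\varepsilon$ on $[0,\frac12]$ and the level $\varepsilon$ on $[\frac12,1]$. There is one change of level, at which $F=E$ and $W_{-\varepsilon,\varepsilon}\cong W$.

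The pencil is a direct sum of three scalar matrices, acting on copies of $W$, $S_E$ and $R_E$. So all transports and identifications act by non-zero scalars on these summands, and are trivial in $\Pi\mathcal B$. The flow is therefore $\theta_{W,E}$. This proves that $\Phi$ is an isomorphism.

### Step 5: projections

Let $K_0(\bar{\mathcal A})$ be the Grothendieck group of $\bar{\mathcal A}$. By Bott periodicity, a loop of isomorphisms $f_z$, $z\in\mathbb T$, has a class in $K_0(\bar{\mathcal A})$, namely that of the based loop $f_zf_1^{-1}$. This class is natural, homotopy invariant and additive under composition. For a projection $p$, the loop $1+(z-1)p$ has class $[p]$.

Choose a polynomial $p'$ with $\|p-p'\|<\frac12$ and a realization $(\alpha,\beta)$ of it. Let $\gamma_z$ be the pencil of $(x+(z-1)\alpha,\beta)$, which realizes $1+(z-1)p'$. By (4.1), $\gamma_zj_{1/2}$ is a loop of isomorphisms with class $[p]$.

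Choose continuous certificates $H_z$. They are invertible because the pencils are split. Their positive spectral projections $P(z)$ can be written as $v_zP(1)v_z^*$ for a loop $v_z$ of graded unitaries, because the stabilizer of $P(1)$ is connected. By (3.1), our loop is homotopic to
$$\gamma_zj_{P(z)}=(\gamma_zv_z|_N)\circ j_{P(1)}\circ v_z^{-1},$$
where $N\in\mathcal B$ is the range of $j_{P(1)}$. The middle factor is constant, and the outer factors are loops of isomorphisms in $\mathcal B$. So $[p]$ is a difference of classes of objects of $\mathcal B$.

It follows that $p\oplus X\cong Y$ for some objects $X,Y$ of $\mathcal B$. Thus $p$ is isomorphic to the cokernel of a left-invertible morphism $X\to Y$. After a small perturbation this morphism is a polynomial. By (4.1) and (3.3), $p$ is isomorphic to some $W_\lambda\in\mathcal B$. This completes the proof of Theorem 2.1. ∎

## 5. Proofs of Theorems B and C

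*Proof of Theorem B.* In each case the models are exactly the representations of the algebra in question.

(1) Take $B=\mathbb C$ and $S_t=R_t=1$, with $T$ a basis of $\mathbb F$. Then $\operatorname{End}_{\mathcal A}(1)=C^*(\mathbb F)$. The component of $1$ in $\Sigma$ is a bouquet of circles indexed by $T$, with no squares.

(2) Take $B=A_1\oplus A_2$ and a single pair $S=1_{A_1}$, $R=1_{A_2}$. Then $\operatorname{End}_{\mathcal A}(S)=A_1*A_2$, generated by $A_1$ and $u^*A_2u$. By finiteness, a generator $\theta_{W,E}$ with $E\neq0$ meets the class of $S$ or $R$ only if $W=0$ and $\dim E=1$. So this component of $\mathcal G$ consists of the groups $\Lambda(A_1)$ and $\Lambda(A_2)$ joined by one free arrow.

(3) Take $B=\mathbb C$, $S_1=S_2=1$ and $R_1=R_2=1\oplus1$. Then $\operatorname{End}_{\mathcal A}(1)=\mathcal O_2*\mathcal O_2$. The edges $(n,1)$, $n\ge0$, form a maximal tree in the component of $1$. The edges $(n,2)$ give generators $g_n$, and the squares give the relations $g_{n+1}=g_{n+2}$ for $n\ge0$. The group is free on $g_0,g_1$.

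(4) A finitely separated graph comes with a partition $\mathsf C_v$ of the edges leaving each vertex $v$ into non-empty finite sets. The algebra $C^*(\mathsf E,\mathsf C)$ is universal for orthogonal vertex projections and edge elements such that, for each $t\in\mathsf C_v$, the row $(e)_{e\in t}$ is a unitary from $S_t=\bigoplus_{e\in t}r(e)$ to $R_t=v$. The monoid $M(\mathsf E,\mathsf C)$ is presented by the vertices and the relations $S_t=R_t$. Finite sums of vertices form an approximate unit, so Corollary 2.2(1) applies with $B=c_0(\mathsf E^0)$. ∎

For Theorem C we need a variant of the Exel–Loring theorem [EL]. Call a representation $\pi$ of $B$ *balanced* if every $\pi(X)$ is finite-dimensional and $\dim\pi(S_t)=\dim\pi(R_t)$ for all $t$.

**Lemma 5.1.** *Suppose $B$ is RFD and every finite-dimensional representation of $B$ is contained in a balanced one. Then every $\operatorname{End}_{\mathcal A}X$ is RFD.*

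*Proof.* Let $\mathcal A_f$ be the quotient of $\mathcal A$ defined by the balanced models. Suppose a pencil $\gamma$ has no certificate, and take the state $\omega$ from the proof of Lemma 3.1.

Since $B$ is RFD, $\omega$ is a weak\* limit of vector states of finite-dimensional representations, given by a net of unit vectors $(\zeta_X,\xi,\eta)$. Enlarge these representations to be balanced, with $\dim\pi(S_t)\ge\dim E_t$.

Regard the tuples $\xi_t,\eta_t$ as operators on $\mathbb C^{\dim E_t}$. Then $\xi_t^*\xi_t-\eta_t^*\eta_t\to0$. Write $\xi_t=v|\xi_t|$ and $\eta_t=v'|\eta_t|$ with $v,v'$ isometries, and choose a unitary $u_t$ with $u_tv=v'$. Then $u_t\xi_t-\eta_t\to0$. The unit vectors thus approach the graph while their images under $\gamma$ tend to zero. So $\hat\gamma$ is not left invertible in $\mathcal A_f$.

By (4.1), a polynomial that is left invertible in $\mathcal A_f$ is therefore left invertible in $\mathcal A$. Apply this to $r-a^*a$ for all $r>\|a\|_{\mathcal A_f}^2$. It follows that the two norms agree on every polynomial $a$. ∎

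*Proof of Theorem C.* We combine point evaluations, as in Goodearl's construction [Go], with Corollary 2.2(2). Let $C$ be separable, unital and RFD, and let $\pi:C\to M_n$ be a unital representation. Take
$$B=C\oplus\mathbb Ce\oplus\mathbb Cq,\qquad S=e^{\oplus(n+1)},\qquad R=1_C\oplus q,\qquad X=1_C\oplus e^{\oplus n}.$$
Put $C'=\operatorname{End}_{\mathcal A}X$, and embed $C$ in $C'$ by $c\mapsto c\oplus\pi(c)$. This embedding has three properties.

- *It induces an isomorphism on $\Lambda$.* Indeed $\operatorname{End}_{\mathcal B}X=C\oplus M_n$, and neither $S$ nor $R$ is isomorphic to a summand of $X$.
- *$C'$ is separable and RFD.* Any finite-dimensional representation can be balanced by increasing first the dimension of $e$ and then that of $q$. So Lemma 5.1 applies.
- *If $\pi(c)\ne0$, then $c$ generates $C'$ as an ideal.* That ideal contains $0\oplus M_n$. It also contains $1_C=\sum_ix_ix_i^*$, where the $x_i:e\to1_C$ are entries of $u$.

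Iterate to obtain $C=C_1\subset C_2\subset\cdots$, fixing a dense sequence in each $C_m$ as it is constructed. At stage $j$, choose the representation $\pi_j$ so that $\|\pi_j(c)\|\ge\frac12\|c\|$ for the first $j$ terms of each of the first $j$ sequences.

Every non-zero $c\in C_m$ then has $\pi_j(c)\ne0$ for some $j\ge m$, and so generates $C_{j+1}$ as an ideal. A non-zero closed ideal of the limit $A$ meets some $C_m$ non-trivially. Hence $A$ is simple.

Each $C_j$ has a tracial state, so $A$ has one by weak\* compactness. It is faithful by simplicity, so $A$ is stably finite. Finally, $\Lambda$ commutes with inductive limits, so $\Lambda(C)\to\Lambda(A)$ is an isomorphism. ∎

## 6. Proof of Theorem A

We choose the pairs $S_t,R_t$ so that a prescribed 2-complex is a component of $\Sigma$. Encoding a complex by competition for resources is an idea from concurrency theory; compare [Zi].

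### Encoding a complex

Let $\Delta$ be the barycentric subdivision of a connected simplicial complex of dimension at most two with fundamental group $G$. Take it countable if $G$ is countable. Let $T_0$ be its vertex set. Pairwise adjacent vertices of $\Delta$ span a simplex, and $T_0$ is the union of three *independent* sets, meaning sets containing no edge.

Let $\Omega\subset\{0,1\}^{T_0}$ be the compact, totally disconnected space of independent sets. Let $m_v\in C(\Omega)$ be the $v$-th coordinate function. For a finitely supported $\sigma:T_0\to\mathbb N=\{0,1,\dots\}$, put
$$|\sigma|=\sum_v\sigma(v),\qquad m_\sigma=\sum_v\sigma(v)m_v,$$
and let $D_n=\{\sigma:m_\sigma\le n\}$.

Each $D_n$ is downward closed, and $D_0=\{0\}$. Each $m_v$ is non-zero, and $m_vm_{v'}=0$ exactly when $v,v'$ are adjacent. So $D_1\setminus\{0\}$ consists of the indicator functions of the simplices of $\Delta$.

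Take
$$B=C(\Omega)\oplus c_0(T_0)\oplus\mathbb Ck\oplus\mathbb C\ell,$$
and let $e_v$ be the minimal projections of $c_0(T_0)$. All automorphism groups in $\mathcal B$ are connected, and
$$V(B)=C(\Omega,\mathbb N)\oplus\bigoplus_v\mathbb Ne_v\oplus\mathbb Nk\oplus\mathbb N\ell$$
is cancellative. For $v\in T_0$ set
$$S_v=m_v+k,\qquad R_v=e_v+3k .$$
Let $\Sigma_0$ be the resulting square complex. For $n,j\ge0$ and $\sigma\in D_n$, consider the vertex
$$x(n,j,\sigma)=(n-m_\sigma)+\sum_v\sigma(v)e_v+2(j+|\sigma|)k .$$

Write $\delta_v$ for the indicator function of $v$, and suppose $j+|\sigma|\ge1$. Comparing coordinates gives three facts about this vertex.

- A $v$-edge leaves it exactly when $\sigma+\delta_v\in D_n$. The edge ends at $x(n,j,\sigma+\delta_v)$.
- A $v$-edge enters it exactly when $\sigma(v)\ge1$ and $j+|\sigma|\ge2$.
- It is the initial corner of a $\{v,v'\}$-square exactly when $\sigma+\delta_v+\delta_{v'}\in D_n$.

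For $j\ge1$, the vertices $x(n,j,\sigma)$ with $\sigma\in D_n$ therefore span a component $Q(n,j)$ of $\Sigma_0$. It is the 2-skeleton of the union of the unit lattice cubes with all vertices in $D_n$. That union is star-shaped about $0$, so **$Q(n,j)$ is simply connected for $j\ge1$.**

The vertices $x(1,0,\sigma)$ with $\sigma\in D_1\setminus\{0\}$ also span a component $Q(1,0)$. It has one vertex for each simplex of $\Delta$, one edge for each codimension-one inclusion, and three squares for each triangle. It is the standard cubical subdivision of $\Delta$, so **$\pi_1Q(1,0)\cong G$.**

Finally, write $Q(0,0)$ for the isolated vertex $0$. Fix $v_0\in T_0$, and let $X$ be an object of class $x(1,0,\delta_{v_0})$.

We now adjoin one more pair $S_*,R_*$ and put $A=\operatorname{End}_{\mathcal A}(S_*)$. The new complex $\Sigma$ is obtained from $\Sigma_0$ by attaching a cylinder over its 1-skeleton, along the translations $w\mapsto w+S_*$ and $w\mapsto w+R_*$. By Corollary 2.2(3), $\Lambda(A)\cong\pi_1(\Sigma,S_*)$.

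### (a) The RFD algebra

Take $S_*=X+\ell$ and $R_*=X+2k$. These lie in the components $Q(1,0)+\ell$ and $Q(1,1)$ of $\Sigma_0$.

If a vertex of either component dominates $X$, then $\sigma(v_0)\ge1$ and $m_\sigma\le m_{v_0}$, so $\sigma=\delta_{v_0}$. Hence exactly one new edge meets these components, namely the edge from $S_*$ to $R_*$, and no new square does. Since $Q(1,1)$ is simply connected, $\Lambda(A)\cong G$.

To apply Lemma 5.1, start with a finite-dimensional representation of $B$. Enlarge it so that $\dim\ell=2\dim k$. Add enough evaluations at three independent sets covering $T_0$ to get
$$\dim m_v\ge2\dim k+\dim e_v\qquad\text{for all }v.$$
Then increase each $\dim e_v$ to obtain equality. Every object involves only finitely many $e_v$, so the resulting representation is balanced. Thus $A$ is RFD. It is separable if $G$ is countable.

### (b) The properly infinite algebra

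Take instead $S_*=X$ and $R_*=2X+2k$. Then $X\oplus X$ is isomorphic in $\mathcal A$ to a summand of $X$, so $A$ is properly infinite.

Put $Q_j=Q(j+1,j)$ for $j\ge0$. The expression $x(n,j,\sigma)$ is additive in its arguments, and $R_*=x(2,1,2\delta_{v_0})$. Subtraction gives, for $w\in V(B)$,
$$w+S_*\in Q_j\iff w\in Q(j,j)\iff w+R_*\in Q_{j+1}.$$
Also $w+R_*$ never lies in $Q_0$, as evaluation at $\emptyset\in\Omega$ shows.

So the component of $X$ in $\Sigma$ is a chain $Q_0,Q_1,Q_2,\dots$, in which $Q_j$ is joined to $Q_{j+1}$ by a cylinder over the connected 1-skeleton of $Q(j,j)$. The first cylinder is a single edge, and $Q_j$ is simply connected for $j\ge1$. Van Kampen's theorem gives $\Lambda(A)\cong\pi_1Q_0\cong G$.

### Property (J)

In both cases write $S_*=X\oplus X_1$ and $R_*=X\oplus X_2$. Represent $g\in G$ by a loop in $Q(1,0)$ based at $X$, and let $y$ be a corresponding automorphism of $X$ in $\mathcal A$.

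Translating the loop by $X_1$ shows that $y\oplus1_{X_1}$ represents $g$ in $\Lambda(A)$. Translating it by $X_2$ gives a loop in $Q(1,1)$ or $Q(2,1)$. These are simply connected, so $y\oplus1_{X_2}$ is homotopic to the identity.

Let $\iota_1:X\to S_*$ be the inclusion. Let $\iota_2:X\to S_*$ be the inclusion into $R_*$ followed by $u_*^{-1}$. Put
$$a=\iota_1(1-y)\iota_2^*,\qquad b=\iota_2\iota_1^* .$$
Then
$$1-ab=y\oplus1_{X_1},\qquad 1-ba=u_*^{-1}(y\oplus1_{X_2})\,u_*\in\operatorname{Exp}(A).$$
This proves (J).

### (c) The simple algebra

For countable $G$, apply Theorem C to the algebra from (a). Property (J) passes along any unital embedding that induces an isomorphism of index groups. This completes the proof of Theorem A. ∎
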